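\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\HH{\mathbb H}\def\T{\mathbb T}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cO{\mathcal O}\def\cQ{\mathcal Q}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cW{\mathcal W}
\def\ML{\mathcal{ML}}\def\PML{\mathcal{PML}}\def\QF{\mathcal{QF}}
\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}
\def\tr{\operatorname{tr}}\def\vol{\operatorname{vol}}\def\dist{\operatorname{dist}}
\def\Trop{\operatorname{Trop}}\def\re{\operatorname{Re}}
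\def\mfi{\mathfrak i}\def\mft{\mathfrak t}\def\mfm{\mathfrak m}
\def\la{\lambda}\def\ga{\gamma}\def\si{\sigma}\def\ve{\varepsilon}\def\vp{\varphi}

\begin{document}
\title{On the distribution at infinity of $\SL(2,\C)$ characters:\\ a mass formula and the density of quasi-Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the symplectic volume near the boundary divisor of the $\SL(2,\C)$-character variety of a surface is shared among the subsets invariant under the mapping class group. Every invariant Borel set equidistributes along the boundary, and its density is positive unless the set is null. The density is given by a mass formula whose total is $(4\pi)^d$ times a Masur--Veech volume, where $d$ is the complex dimension. It follows that the moduli space of quasi-Fuchsian manifolds has finite volume, and that the proportion of quasi-Fuchsian characters among characters of bounded height converges to a number strictly between $0$ and $1$. The same number is the density of Higgs bundles with quasi-Fuchsian monodromy. The mass formula holds for closed surfaces, for cusped surfaces, and for almost every relative character variety.
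\end{abstract}
\tableofcontents

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures, where $2g+n\geq 3$ and $(g,n)\neq(0,3)$. Put
$$
k=3g-3+n,\qquad d=2k.
$$
If $n=0$, we write $\cR$ for the character variety $\mathrm{Hom}(\pi_1(\Sigma),\SL(2,\C))/\!/\SL(2,\C)$. If $n>0$, we write $\cR=\cR_{g,n,\mft}$ for the relative character variety on which the peripheral traces are $\mft=(t_1,\ldots,t_n)$. In both cases $\cR$ is an irreducible affine variety of dimension $d$; see \cite{RBC,Wh}.

Goldman's holomorphic symplectic form $\omega$ \cite{G1} gives a measure
$$
\vol=|\omega^k/k!|^2
$$
on $\cR$. We normalize $\omega$ to be $\sum d\ell_j\wedge d\tau_j$ in Fenchel--Nielsen coordinates, and $|dz_1\wedge\cdots\wedge dz_d|^2$ to be Lebesgue measure on $\C^d$. The pure mapping class group preserves $\vol$. We denote by $\Gamma$ its quotient by the finite subgroup that acts trivially.

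\subsection{Characters at infinity and the main results}

The shape of $\cR$ at infinity is now well understood. Farajzadeh-Tehrani and Frohman \cite{FF} compactified $\cR_{g,n,\mft}$ by a toric divisor which does not depend on $\mft$ and whose moment polytope complex is a sphere. With Ayilliath-Kutteri \cite{AFF}, they did the same for closed surfaces and related the sphere to Thurston's boundary. The log Calabi--Yau property is proved in \cite{Wh,AB}. Huang and Su \cite{HS1,HS2} have proved the geometric P=W conjecture, which compares the boundary with the Hitchin fibration, for closed surfaces and for generic local monodromies.

These results describe the space near infinity, but they do not say which representations one finds there.

\begin{question}\label{Q}
What does a typical character near the boundary divisor look like? For instance, is it the holonomy of a hyperbolic $3$-manifold?
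\end{question}

A property of a representation that does not refer to a marking, such as discreteness, defines a $\Gamma$-invariant subset of $\cR$. The basic example is the open set $\QF$ of quasi-Fuchsian characters, which is defined when $n=0$ or $\mft=(-2,\ldots,-2)$. The group $\Gamma$ acts properly discontinuously on $\QF$. More generally it does so on the set $\cB$ of \textbf{simple stable} characters, those whose orbit maps to $\HH^3$ send the lifts of simple closed geodesics to uniform quasi-geodesics; cf.\ \cite{Bow,TWZ,MPT,Min}. The action on the complement of $\QF$ is expected to be ergodic; see \cite{G2,Ca} for this circle of problems, and \cite{BC} for the equality $\cB=\QF$ on $\Sigma_{1,1}$.

\medskip
{\it Theorems~\ref{mass_th}--\ref{QF_th} answer Question~\ref{Q} for all $\Gamma$-invariant properties at once, without a classification of the invariant sets. Each such property holds with a limiting probability, which is the same in every direction at infinity and is given by a mass formula. The probability of being quasi-Fuchsian is neither $0$ nor $1$.}
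\medskip

\begin{definition}
We call $\mft\in\C^n$ \textbf{admissible} if some automorphism of the field $\C$ takes it into $(-\infty,-2]^n$.
\end{definition}

The point $(-2,\ldots,-2)$ is admissible. So is every point with algebraically independent coordinates, and hence almost every point of $\C^n$. \emph{Throughout the paper, either $n=0$ or $\mft$ is admissible.}

Let $\cC$ be the set of conjugacy classes of $\pi_1(\Sigma)$, and $\cS$ the set of essential non-peripheral simple closed curves. For $\rho\in\cR$, let $\ell_\rho(\ga)$ be the translation length of $\rho(\ga)$ in $\HH^3$. Let $\ML$ be the space of compactly supported measured laminations, embedded in $\R^\cC$ by the intersection numbers $i(\la,\ga)$. The Thurston measure $\mu$ on $\ML$ is normalized by counting: $\mu(U)$ is the limit of $R^{-d}$ times the number of integral multi-curves in $RU$. The number
\begin{equation}\label{MV}
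v_{g,n}=(\mu\times\mu)\Big(\big\{(\si,\la)\colon \si\text{ and }\la\text{ jointly fill }\Sigma,\ i(\si,\la)\leq1\big\}\big/\Gamma\Big)
\end{equation}
is finite. It is a normalization of the Masur--Veech volume of the moduli space of quadratic differentials.

\begin{definition}
A character $\rho$ is \textbf{regular} on an open cone $\cO\subset\ML-\{0\}$ if the restriction of $\ell_\rho$ to $\cO\cap\cS$ extends to a positive continuous function on $\cO$, homogeneous of degree one. We denote the extension by $\ell_\rho$ too, and call $(\rho,\la)$ a \textbf{regular pair} for every $\la\in\cO$. The \textbf{mass} of a $\Gamma$-invariant Borel set $K\subset\cR$ is
$$
\mfm(K)=(\vol\times\mu)\Big(\big\{\text{regular pairs }(\rho,\la)\colon \rho\in K,\ \ell_\rho(\la)\leq1\big\}\big/\Gamma\Big).
$$
\end{definition}

We show in Section~\ref{regular_sec} that the regular pairs have a fundamental domain up to a null set, so the quotient makes sense even when $K/\Gamma$ does not.

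\begin{theorem}[Mass formula]\label{mass_th}
We have
$$
\mfm(\cR)=(4\pi)^d\,v_{g,n}.
$$
In particular, the total mass is finite and independent of $\mft$. A $\Gamma$-invariant Borel set $K$ has $\mfm(K)=0$ if and only if $\vol(K)=0$.
\end{theorem}

The position of a large character relative to the boundary is recorded by the sizes and the arguments of its traces. For $R\geq1$ and almost every $\rho$, put
$$
\Trop_R(\rho)=\Big(\frac{\ell_\rho(\ga)}{R},\ \frac{\tr\rho(\ga)}{|\tr\rho(\ga)|}\Big)_{\ga\in\cC}\in\R^\cC\times(S^1)^\cC .
$$
For $\la\in\ML$, let $\Lambda_\la\subset\R$ be the group generated by the numbers $i(\la,\ga)$. We embed $\T_\la=\mathrm{Hom}(\Lambda_\la,S^1)$ in $(S^1)^\cC$ by evaluation at these numbers. For almost every $\la$ it is a torus of dimension $d$.

Fix a finite set $A\subset\cS$ whose traces generate $\C[\cR]$; see \cite{Bu}. Positive weights $w_\ga$ define a \textbf{height} and a compact polyhedron
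$$
H(\rho)=\max_{\ga\in A}|\tr\rho(\ga)|^{1/w_\ga},\qquad
P_H=\{\la\in\ML\colon i(\la,\ga)\leq w_\ga\ \ \forall\,\ga\in A\}.
$$
The sets $\{H>T\}$ are deleted neighborhoods of the boundary divisor in the corresponding weighted projective compactification.

\begin{theorem}[Equidistribution]\label{equi_th}
There is a $\Gamma$-invariant ergodic measure $\widehat\mu$ on $\R^\cC\times(S^1)^\cC$ which projects to $\mu$, whose fiber over almost every $\la$ is the Haar probability measure on a translate of $\T_\la$, and which has the following property. For every $\Gamma$-invariant Borel set $K\subset\cR$,
\begin{equation}\label{equi}
R^{-d}\,(\Trop_R)_*(\vol|_K)\longrightarrow\frac{\mfm(K)}{v_{g,n}}\;\widehat\mu\qquad\text{as }R\to\infty,
\end{equation}
in the vague topology of Section~\ref{basic_sec}. In particular,
\begin{equation}\label{growth}
\lim_{T\to\infty}\frac{\vol(K\cap\{H\leq T\})}{(2\log T)^d}=\frac{\mfm(K)}{v_{g,n}}\,\mu(P_H).
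\end{equation}
\end{theorem}

Thus $K$ has a \textbf{density}
$$
\delta(K)=\lim_{T\to\infty}\frac{\vol(K\cap\{H\leq T\})}{\vol\{H\leq T\}}=\frac{\mfm(K)}{(4\pi)^d\,v_{g,n}},
$$
which does not depend on $H$. Unlike most asymptotic densities, $\delta$ is countably additive. It is a probability measure on the invariant Borel sets, and it has the same null sets as $\vol$.

For $\rho\in\cB$ the function $\ell_\rho$ extends to all of $\ML$, and we put
$$
B(\rho)=\mu\{\la\in\ML\colon\ell_\rho(\la)\leq1\}.
$$
On Teichm\"uller space, this is the function introduced by Mirzakhani in \cite{Mi1}.

\begin{theorem}[Quasi-Fuchsian groups]\label{QF_th}
The quotient $\cB/\Gamma$ has finite volume, and every $\Gamma$-invariant Borel set $K\subset\cB$ satisfies
\begin{equation}\label{siegel}
\delta(K)=\frac{1}{(4\pi)^d\,v_{g,n}}\int_{K/\Gamma}B(\rho)\,d\vol(\rho).
\end{equation}
If $n=0$ or $\mft=(-2,\ldots,-2)$, then the moduli space $\QF/\Gamma$ has finite volume and
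$$
0<\delta(\QF)<1.
$$
\end{theorem}

Consequently, a random character of large height is quasi-Fuchsian with probability close to $\delta(\QF)$. When it is, the unmarked $3$-manifold does not degenerate as the height grows: its law converges to a multiple of $B\,d\vol$ on $\QF/\Gamma$. The non-abelian Hodge correspondence turns these statements into statements about the Hitchin fibration.

\begin{corollary}\label{Higgs_cr}
Let $X$ be a closed Riemann surface of genus $g\geq2$. Identify $\cR$ with the moduli space of $\SL(2,\C)$-Higgs bundles on $X$, and let $\Phi$ denote the Higgs field. If $F\geq0$ is a non-zero continuous function with compact support on the Hitchin base $H^0(X,K_X^2)$, then every $\Gamma$-invariant Borel set $K$ satisfies
$$
\lim_{R\to\infty}\frac{\int_KF(R^{-2}\det\Phi)\,d\vol}{\int_\cR F(R^{-2}\det\Phi)\,d\vol}=\delta(K).
$$
In particular, the Higgs bundles with quasi-Fuchsian monodromy have the same positive density over every sector of the Hitchin base.
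\end{corollary}

\begin{remark}
The closest earlier results concern the real locus. Papadopoulos and Penner \cite{PP} showed that the Weil--Petersson form is asymptotic to Thurston's form, and Mirzakhani \cite{Mi3} studied the growth of Weil--Petersson volume in Fenchel--Nielsen coordinates. Theorem~\ref{mass_th} is a complex counterpart of her identity \cite{Mi2} between the integral of $B$ over the moduli space of curves and the Masur--Veech volume. For $K=\cR$, the order of growth in (\ref{growth}) is the one expected from the general theory of \cite{CT}. Orbit counting for a fixed positive length function is treated in \cite{Mi3,EPS,RS}, but those theorems do not apply outside $\cB$. The finiteness in Theorem~\ref{QF_th} should be compared with the result of Choi and Jung \cite{CJ} that the quotients of the higher rank Hitchin components have infinite volume.
\end{remark}

\begin{remark}
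We do not prove that $\Gamma$ is ergodic on the complement of $\QF$, we do not evaluate $\delta(\QF)$ in closed form, and we do not treat non-admissible $\mft$. Theorems~\ref{mass_th} and~\ref{equi_th} do reduce the first problem to the boundary, since an invariant set of density zero in a single sector at infinity is null.
\end{remark}

\noindent\textbf{Outline of the proof.}
In complex Fenchel--Nielsen coordinates, $\vol$ is Lebesgue measure and every trace is asymptotic to a monomial along almost every ray. This gives the limit of the total volume. A Fourier argument shows that the limit is ergodic, so each limit point of the left side of (\ref{equi}) is a multiple of $\widehat\mu$. The main task is to find that multiple. One cannot unfold over $K/\Gamma$, because the action on $K$ may be recurrent. We therefore add a lamination and unfold over regular pairs. Seen from markings that converge to $\la$, a regular pair $(\rho,\la)$ cannot be distinguished from a pair of laminations, that is, from a quadratic differential. Mixing of the Teichm\"uller flow then computes the limit. This use of mixing is due to Margulis; see \cite{Mi1,ABEM} for related arguments in Teichm\"uller theory.

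\section{Volume near the boundary divisor}\label{volume_sec}

Section~\ref{basic_sec} lists the facts about laminations that we use. In Sections~\ref{FN_sec} and~\ref{limit_sec} we construct $\widehat\mu$ as the limit of the total volume, and in Section~\ref{erg_sec} we show that it is ergodic.

\subsection{Basic facts about laminations and length functions}\label{basic_sec}

Fix a complete hyperbolic metric of finite area on $\Sigma$, and let $|\la|$ denote length in this metric. We call $\la\in\ML-\{0\}$ \textbf{generic} if its stabilizer in $\Gamma$ is trivial and $i(\la,\si)>0$ for every $\si$ that is not a multiple of $\la$. We need the following classical results.

\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item\label{L1} Almost every $\la$ is generic \cite{M1}, and $\Gamma$ acts ergodically on $(\ML,\mu)$ \cite{M2}.
\item\label{L2} The open set $\cQ\subset\ML\times\ML$ of jointly filling pairs is the space of non-zero integrable quadratic differentials over Teichm\"uller space \cite{GM}. Hence $\Gamma$ acts properly discontinuously on it. The area is $i(\si,\la)$, the measure $\mu\times\mu$ is a multiple of the Masur--Veech measure, and $(\si,\la)\mapsto(\si/R,R\la)$ is the Teichm\"uller flow. Each level set of the area in $\cQ/\Gamma$ has finite measure, and the flow is mixing on it \cite{M1,V}.
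\item\label{L3} Suppose $R_j\to\infty$ and $\ell_{\rho_j}/R_j$ converges in $\R^\cC$. If the $\rho_j$ are hyperbolic structures with fixed boundary lengths, then the limit lies in $\ML$ (Thurston; see \cite{Sk}). If the $\rho_j$ are arbitrary and the limit is a generic lamination with dual tree $\cT$, then for each $y\in\cT$ there are $y_j\in\HH^3$ with
$$
\dist(y_j,\rho_j(\ga)y_j)/R_j\longrightarrow\dist(y,\ga y)\qquad\forall\,\ga\in\pi_1(\Sigma).
$$
This is the convergence theorem of Bestvina and Paulin \cite{Be,Pa}, combined with the fact that an irreducible minimal tree is determined by its length function \cite{CM}.
\end{enumerate}

For a function $\ell$ on curves, put $h(\ell)=\max_{\ga\in A}\ell(\ga)$ and $(\vp\ell)(\ga)=\ell(\vp^{-1}\ga)$. We have
\begin{equation}\label{trace-length}
\big|\ell_\rho(\ga)-2\log^+|\tr\rho(\ga)|\big|\leq2\log2 .
\end{equation}
Since the traces of $A$ generate $\C[\cR]$, there are constants $c_\ga$ with $\ell_\rho(\ga)\leq c_\ga(1+h(\ell_\rho))$. Let $\widehat E$ be the closure of the union of the images of the maps $\Trop_R$, $R\geq1$, and let $E$ be its projection to $\R^\cC$. Then $h$ is proper on $E$ and on $\widehat E$, so these are locally compact metrizable $\Gamma$-spaces. We put
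$$
\nu^K_R=R^{-d}(\Trop_R)_*(\vol|_K).
$$
Convergence of measures is always tested against $C_c(\widehat E)$.

\subsection{Complex Fenchel--Nielsen coordinates}\label{FN_sec}

We use a version of these coordinates in which the holonomy is rational; compare \cite{Ka,Bon}. Fix a pants decomposition $\ga_1,\ldots,\ga_k$ and write $t_p=-2\cosh(b_p/2)$. Let
$$
\zeta=(L,s)\in\C^k\times\C^k,\qquad\re L_j>0.
$$
Label $\ga_j$ by $L_j$ and the $p$-th puncture by $b_p$. For a pair of pants with labels $\alpha_1,\alpha_2,\alpha_3$, glue two ideal triangles in $\HH^3$ with the complex shear $(\alpha_1+\alpha_2-\alpha_3)/2$ and its cyclic permutations. The holonomy of the $i$-th boundary fixes a vertex of the first triangle and has multiplier $e^{\alpha_i}$. If $\alpha_i=L_j$, it has a second fixed point. In that case let $w$ be the coordinate on the Riemann sphere in which the vertex is $\infty$, the second fixed point is $0$, and the other two vertices, ordered by the orientation, differ by $1$. Join the two sides of $\ga_j$ by $w'=-e^{s_j}/w$.

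This gives a representation into $\PGL(2,\C)$ that is holomorphic in $(\zeta,b)$. When $\zeta$ and $b$ are real, it is the hyperbolic structure with lengths $L_j$ and with twists that differ from $s_j$ by functions of $(L,b)$. Lift one such structure to $\SL(2,\C)$ so that the $\ga_j$ and the peripheral loops have negative traces. The parameter space is simply connected, so the lift extends. For fixed $b$ we obtain a holomorphic map
$$
\Psi\colon\{\re L_j>0\}\longrightarrow\cR,\qquad\tr\Psi(\zeta)(\ga_j)=-2\cosh(L_j/2).
$$
The projective family has period $4\pi\mfi$ in each variable, so $\Psi$ has period $8\pi\mfi$. The Dehn twist $T_j$ about $\ga_j$, with a suitable sign, acts on the projective family by $s_j\mapsto s_j+L_j$. By construction,
\begin{equation}\label{rational}
\big(\tr\Psi(\zeta)(\ga)\big)^2\in\Q\big(e^{\zeta_1/2},\ldots,e^{\zeta_d/2}\big)\big[e^{\pm b_1/2},\ldots,e^{\pm b_n/2}\big]\qquad\forall\,\ga\in\cC .
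\end{equation}

\begin{remark}\label{Galois_rmk}
If $\mft$ is admissible, an automorphism of $\C$ takes every $e^{b_p/2}$ to a positive real number. Hence the numerators and denominators of the functions (\ref{rational}) involve the same monomials as they do for some real $b$. This is the only use of admissibility. For example, no trace vanishes identically on the image of $\Psi$. Also $\tr[\ga,\ga']\not\equiv2$ there if $\ga$ and $\ga'$ do not commute, because this is true for hyperbolic structures.
\end{remark}

Write $\zeta=x+\mfi\theta$ with $x\in\R_{>0}^k\times\R^k$. Let $d\theta$ be the Haar probability measure on $(\R/8\pi\Z)^d$, and put $\kappa=2^{2g-3+n}$.

\begin{lemma}\label{FN_lm}
We have $\vol=(4\pi)^d\kappa^{-1}\,\Psi_*(dx\,d\theta)$.
\end{lemma}

\begin{proof}
For real $(\zeta,b)$, Wolpert's formula \cite{Wp} gives $\Psi^*(\omega^k/k!)=\pm\,d\zeta_1\wedge\cdots\wedge d\zeta_d$. By analytic continuation this holds for all $(\zeta,b)$. It remains to find the degree of $\Psi$ modulo $8\pi\mfi\Z^d$.

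Since $\cR$ is irreducible, almost every $\rho$ is loxodromic on each $\ga_j$ and irreducible on each pair of pants. Such a $\rho$ determines $L$ modulo $4\pi\mfi$, which gives $2^k$ choices. For each choice, $\rho$ and $\Psi(L,0)$ are conjugate on every pair of pants. So they differ by gluing matrices $\mathrm{diag}(e^{s_j/2},e^{-s_j/2})$. Two tuples of gluing matrices give the same character exactly when they differ by the action of the automorphisms $\pm1$ of the $2g-2+n$ pairs of pants. This leaves $\kappa$ tuples, each with $2^k$ values of $s$. The degree is therefore $2^d\kappa$, and $(8\pi)^d/2^d=(4\pi)^d$.
\end{proof}

For each $j$, choose $\ga'_j\in\cS$ that meets $\ga_j$ in $r_j\in\{1,2\}$ points and misses the other pants curves. Then
\begin{equation}\label{dual}
\tr\Psi(L,s)(\ga'_j)=D^+_j(L)\,e^{r_js_j/2}+D^0_j(L)+D^-_j(L)\,e^{-r_js_j/2}.
\end{equation}
By (\ref{rational}), the squares of the three coefficients are rational functions of the $e^{L_i/2}$. Neither $D_j^+$ nor $D_j^-$ vanishes identically, because the hyperbolic length of $\ga_j'$ is a proper function of the real twist.

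\subsection{The limit of the total volume}\label{limit_sec}

Call $x\in\R_{>0}^k\times\R^k$ \textbf{irrational} if its coordinates are linearly independent over $\Q$.

\begin{lemma}\label{mono_lm}
For irrational $x$ and $\ga\in\cC$, there are $m_\ga(x)\in\frac14\Z^d$ and $a_\ga(x)\in\C^*$ such that
\begin{equation}\label{mono}
\tr\Psi(Rx+\mfi\theta)(\ga)=a_\ga(x)\,e^{\langle m_\ga(x),\,Rx+\mfi\theta\rangle}\,(1+o(1))\qquad\text{as }R\to\infty,
\end{equation}
uniformly in $\theta$. There is $\tau(x)\in\ML$ with $i(\tau(x),\ga)=2\langle m_\ga(x),x\rangle$ for all $\ga$. The map $\tau$ is injective, and $\tau_*dx$ is absolutely continuous with respect to $\mu$.
\end{lemma}

\begin{proof}
As $x$ is irrational, the numerator and the denominator of (\ref{rational}) each have exactly one monomial of largest growth. This proves the square of (\ref{mono}). The sign of the square root is constant on the connected set $\{R\geq R_0\}\times\R^d$, which gives (\ref{mono}).

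By Remark~\ref{Galois_rmk}, we may assume that $b$ is real when we study the exponents. Then $\Psi(Rx)$ is a family of hyperbolic structures with fixed boundary lengths. By (\ref{trace-length}) and \ref{L3}, the function $2\langle m_\ga(x),x\rangle=\lim\ell_{\Psi(Rx)}(\ga)/R$ is a measured lamination $\tau(x)$.

Write $x=(l,y)$. Then $i(\tau(x),\ga_j)=l_j$, and replacing $y_j$ by $y_j+l_j$ replaces $\tau(x)$ by $T_j\tau(x)$. By (\ref{dual}), for all large $N$ we have
$$
i\big(T_j^N\tau(x),\ga'_j\big)=r_j(y_j+Nl_j)+\beta_j(l),
$$
where $\beta_j$ is the rational piecewise linear function that gives the growth rate of $(D_j^+)^2$. Hence there are rational piecewise linear maps $G_N\colon\ML\to\R^d$ such that $x=G_N(\tau(x))$ for all large $N$. So $\tau$ is injective. If $Z\subset\ML$ is null, then $\tau^{-1}(Z)\subset\bigcup_NG_N(Z)$ is null.
\end{proof}

The proof also shows that $\Lambda_{\tau(x)}$ is free abelian of rank $d$. Since $x$ is irrational, the vectors $m_\ga(x)$ satisfy the same integral relations as the numbers $i(\tau(x),\ga)$. Therefore the homomorphism $\theta\mapsto(e^{\mfi\langle m_\ga(x),\theta\rangle})_\ga$ has image $\T_{\tau(x)}$. We define $\widehat\mu$ to be the image of $\kappa^{-1}dx\,d\theta$ under
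\begin{equation}\label{hatmu}
(x,\theta)\longmapsto\Big(\tau(x),\ \Big(\frac{a_\ga(x)}{|a_\ga(x)|}\,e^{\mfi\langle m_\ga(x),\theta\rangle}\Big)_{\ga\in\cC}\Big).
\end{equation}
As $\tau$ is injective, the fibers of $\widehat\mu$ are the ones described in Theorem~\ref{equi_th}.

\begin{proposition}\label{total_pr}
The measures $\nu_R^\cR$ are locally finite and converge to $(4\pi)^d\,\widehat\mu$. The measure $\widehat\mu$ is $\Gamma$-invariant and projects to $\mu$.
\end{proposition}

\begin{proof}
By Lemma~\ref{FN_lm}, for $f\in C_c(\widehat E)$ we have
$$
\int f\,d\nu_R^\cR=(4\pi)^d\kappa^{-1}\int f\big(\Trop_R\Psi(Rx+\mfi\theta)\big)\,dx\,d\theta .
$$
By Lemma~\ref{mono_lm}, the argument of $f$ converges almost everywhere to (\ref{hatmu}). We must show that the region $|x|>N$ contributes little when $N$ is large, uniformly in $R\geq1$. Below, $C$ denotes constants independent of $R$ and $N$.

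Where the integrand is non-zero, we have $\re L_j\leq CR$ and $|\tr\Psi(L,s)(\ga_j')|\leq e^{CR}$. By (\ref{dual}), at such points
$$
\frac{|\re s_j|}{R}\leq Y(L):=C\Big(1+\frac1R\sum_D\big|\log|D(L)|\big|\Big),
$$
where $D$ runs over the coefficients in (\ref{dual}) that are not identically zero.

If $p$ is a non-zero Laurent polynomial and $q<\infty$, the $L^q$-norm of $\log|p|$ on the torus with logarithmic radii $u$ is at most $C(1+|u|)$. Indeed, after division by the modulus of its largest term, $p$ lies in a compact set of non-zero trigonometric polynomials of bounded degree. On this set the $L^q$-norm of the logarithm is bounded, by the Remez inequality.

Hence the integral of $Y^{k+1}$ over $\re L/R\in(0,C]^k$ and the angles is at most $C$. The region where some $|\re s_j|/R$ exceeds $N$ therefore contributes at most
$$
C\int_{Y>N}Y^k\leq C/N .
$$
This proves local finiteness and convergence. The limit is $\Gamma$-invariant because each $\nu_R^\cR$ is.

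The projection $\kappa^{-1}\tau_*dx$ of $\widehat\mu$ is thus invariant, locally finite and absolutely continuous. By \ref{L1} it is a multiple of $\mu$. To find the factor, take a fundamental domain for $\langle T_1,\ldots,T_k\rangle$ in $\{\la\colon0<i(\la,\ga_j)\leq1\ \forall j\}$. Since $\tau$ commutes with these twists, the projection gives it the measure
$$
\kappa^{-1}\int_{(0,1]^k}l_1\cdots l_k\,dl .
$$
In Dehn--Thurston coordinates the twists act by the same shears, and the parity conditions on multi-curves define a sublattice of index $\kappa$ in $\Z^d$. So $\mu$ gives the same number, and the factor is $1$.
\end{proof}

In particular $\ML\subset E$. So $h$ is proper on $\ML$, and the curves of $A$ fill $\Sigma$.

\subsection{Ergodicity at infinity}\label{erg_sec}

\begin{proposition}\label{erg_pr}
The action of $\Gamma$ on $(\widehat E,\widehat\mu)$ is ergodic.
\end{proposition}

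\begin{proof}
Let $G$ be a bounded invariant function, and let $\widehat\mu_\la$ be the fiber of $\widehat\mu$ over $\la$. Write $\xi\in\Lambda_\la$ as a finite sum $\sum n_\ga\,i(\la,\ga)$ with $n_\ga\in\Z$, and put
$$
\widehat G(\la,\xi)=\Big|\int G(\la,u)\prod_\ga u_\ga^{-n_\ga}\,d\widehat\mu_\la(u)\Big|.
$$
This is the absolute value of a Fourier coefficient on $\T_\la$, so it does not depend on the chosen expression for $\xi$. Mapping classes only permute the coordinates. Hence $\widehat G(\vp\la,\xi)=\widehat G(\la,\xi)$ for $\vp\in\Gamma$, with the same real number $\xi$ on both sides.

Suppose that $G$ is non-constant on a set of fibers of positive measure. By \ref{L1}, it is then non-constant on almost every fiber. Since $\sum_\xi\widehat G(\la,\xi)^2<\infty$, the maximum of $\widehat G(\la,\cdot)$ on $\Lambda_\la-\{0\}$ is attained at finitely many points. Let $\xi(\la)$ be the largest of them. This is an invariant measurable function, so it is almost everywhere equal to a constant $\xi_0\neq0$. But $\xi_0\in\Lambda_{\tau(x)}$ forces $x$ to lie on one of the countably many hyperplanes $2\langle m,x\rangle=\xi_0$, with $m\in\frac14\Z^d$. This is a contradiction.

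So $G$ is a function of $\la$ alone, and it is constant by \ref{L1}.
\end{proof}

\section{Masses of invariant sets}

In Section~\ref{regular_sec} we produce regular pairs and show that $\Gamma$ has a fundamental domain on them. In Section~\ref{mixing_sec} we compare them with quadratic differentials. Theorems~\ref{mass_th} and~\ref{equi_th} are proved in Section~\ref{proof_sec}.

\subsection{Regular pairs}\label{regular_sec}

All simple closed geodesics lie in a compact subsurface $\Sigma_0$. Choose a bounded Borel fundamental domain $D_0$ for its preimage in $\HH^2$. Let $g_T$ be the geodesic flow, and let $v$ be a unit vector whose geodesic stays in $\Sigma_0$. Lift this geodesic so that it starts in $D_0$, and define $[v]_T\in\pi_1(\Sigma)$ by requiring the lift to be in $[v]_TD_0$ at time $T$. For an isometric action of $\pi_1(\Sigma)$ on a space with base point $y$, put
$$
a_T(v)=\dist\big(y,[v]_T\,y\big).
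$$
Let $\delta_0$ be a hyperbolicity constant for the Gromov products $(\cdot|\cdot)$ in $\HH^3$. The first part of the next proof is the usual local-to-global argument.

\begin{lemma}\label{local_lm}
Let $\rho$ be a representation, $y\in\HH^3$, $\cO\subset\ML-\{0\}$ an open cone, and $T,c>0$. Suppose that every $v$ tangent to a curve in $\cO\cap\cS$ satisfies
\begin{equation}\label{local}
a_T(v)+a_T(g_Tv)-a_{2T}(v)\leq2c\qquad\text{and}\qquad a_T(v)\geq3c+2\delta_0 .
\end{equation}
Then $\rho$ is regular on $\cO$, and $\ell_\rho(\la)\geq c|\la|/T$ for $\la\in\cO$.
\end{lemma}

\begin{proof}
Put $y_j=\rho([v]_{jT})y$. By (\ref{local}), $(y_{j-1}|y_{j+1})_{y_j}\leq c$. We claim that $(y_0|y_{j+1})_{y_j}\leq c+\delta_0$ for all $j\geq0$. If this holds for $j-1$, then
$$
(y_0|y_{j-1})_{y_j}=\dist(y_{j-1},y_j)-(y_0|y_j)_{y_{j-1}}>c+\delta_0,
$$
and the hyperbolicity inequality gives the claim for $j$. Summing, we obtain $a_{NT}(v)\geq Nc$. So the curves in $\cO$ map to uniform quasi-geodesics, and $\ell_\rho(\ga)\geq c|\ga|/T$ for these curves.

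Now replace the orbit map by a continuous equivariant map $\HH^2\to\HH^3$. This changes all the $a_u$ by a bounded amount and makes them continuous on the unit tangent bundle. By the Morse lemma,
$$
a_{u+u'}(v)=a_u(v)+a_{u'}(g_uv)+O(1)
$$
along the curves in $\cO$. So the average of $a_u/u$ over such a curve $\ga$ differs from $\ell_\rho(\ga)/|\ga|$ by $O(1/u)$, uniformly in $\ga$. For fixed $u$ this average extends continuously to $\PML$, by integration against the flow-invariant probability measure of a lamination. Hence $\ell_\rho(\ga)/|\ga|$ extends continuously to $\cO$.
\end{proof}

\begin{lemma}\label{some_lm}
Almost every $\rho\in\cR$ is regular on some non-empty open cone.
\end{lemma}

\begin{proof}
By Remark~\ref{Galois_rmk}, for almost every $\rho$ the $\rho(\ga_j)$ are loxodromic and distinct lifts of the pants curves have disjoint pairs of fixed points. Let $Z$ be the compact set of unit vectors tangent to the complete simple geodesics in $\Sigma_0$ that cross no $\ga_j$. These geodesics are the $\ga_j$ and finitely many others, each of which spirals toward pants curves at both ends. The two ends of a lift of such a geodesic map to quasi-geodesic rays with distinct endpoints. So all these geodesics map to uniform quasi-geodesics.

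By the Morse lemma, the first expression in (\ref{local}) is bounded on $Z$ independently of $T$, while $a_T\to\infty$ uniformly on $Z$. Since $a_T$ is continuous up to an error that is bounded independently of $T$, the inequalities (\ref{local}) hold on a neighborhood of $Z$ for suitable $c$ and $T$. Simple closed geodesics that converge in $\PML$ to $\ga_1+\cdots+\ga_k$ accumulate only on $Z$. So Lemma~\ref{local_lm} applies to a cone around this multi-curve.
\end{proof}

For the rest of this section, fix two generic laminations $\tau_0$ and $\la_0$ that are not proportional. We choose $\la_0$ so that simple closed geodesics converging to it in $\PML$ also converge to its support in the Hausdorff topology. This holds whenever the complementary regions are ideal triangles and once-punctured monogons, and on $\Sigma_{1,1}$ it holds for every irrational slope.

\begin{lemma}\label{stable_lm}
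There are an open cone $\cO\ni\la_0$, an open neighborhood $U$ of $\tau_0$ in $E$, and constants $R_0,C_0$ with the following property. If $R\geq R_0$ and $\ell_\rho/R\in U$, then $\rho$ is regular on $\cO$ and
$$
C_0^{-1}R|\la|\leq\ell_\rho(\la)\leq C_0R|\la|\qquad\forall\,\la\in\cO .
$$
\end{lemma}

\begin{proof}
Let $a^0_T$ be defined by the tree dual to $\tau_0$. It differs by at most a constant $c_0>0$ from the $\tau_0$-measure of the geodesic segment of length $T$, and that measure is additive. So the first expression in (\ref{local}) is at most $3c_0$ for $a^0$.

The $\tau_0$-measure of a segment of length $T$ in a leaf of $\la_0$ tends to infinity uniformly, because $\la_0$ is minimal and crosses $\tau_0$. So we can choose $T$ and $\cO$ such that $a^0_T\geq20c_0$ along all the curves in $\cO$.

Only finitely many elements of $\pi_1(\Sigma)$ occur as $[v]_T$ or $[v]_{2T}$. By \ref{L3}, if $U$ is small and $R_0$ is large, there is a base point in $\HH^3$ for which
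$$
|a_T/R-a^0_T|\leq c_0\qquad\text{and}\qquad|a_{2T}/R-a^0_{2T}|\leq c_0 .
$$
Then (\ref{local}) holds with $c=3c_0R$, and Lemma~\ref{local_lm} gives regularity and the lower bound. The upper bound follows from $\ell_\rho(\ga)\leq|\ga|\sup a_T/T$.
\end{proof}

\begin{lemma}\label{proper_lm}
Let $\la_1$ be generic and let $\cO_1\ni\la_1$ be an open cone. There is a compact neighborhood $V_1\subset\cO_1$ of $\la_1$ such that, for each $M>0$, only finitely many $\vp\in\Gamma$ have the following property. There are $\la\in V_1$ and $\ell\colon\cS\to\R_{\geq0}$ with
$$
\ell\geq M^{-1}|\cdot|\ \text{ on }\cO_1\cap\cS,\qquad h(\vp\ell)\leq M,\qquad|\vp\la|\leq M .
$$
\end{lemma}

\begin{proof}
The function $i(\la_1,\cdot)$ is positive on the compact set of unit laminations outside $\cO_1$. So there are $V_1$ and $c>0$ such that $i(\la,\ga)\geq c|\ga|$ for all $\la\in V_1$ and $\ga\in\cS-\cO_1$.

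Let $\vp$ have the stated property, and let $\ga\in A$. If $\vp^{-1}\ga\in\cO_1$, then $|\vp^{-1}\ga|\leq M^2$. Otherwise $|\vp^{-1}\ga|\leq i(\vp\la,\ga)/c$, which is also bounded in terms of $M$. Since $A$ fills $\Sigma$, there are only finitely many such $\vp$.
\end{proof}

Let $\cW$ be the Borel set of regular pairs $(\rho,\la)$ with $\la$ generic. The group $\Gamma$ acts freely on $\cW$. By Lemma~\ref{proper_lm}, the function $h(\ell_\rho)+|\la|$ has finite sublevel sets on each orbit. Choosing a minimum on each orbit in a Borel way gives a fundamental domain. Thus $\mfm(K)$ is well defined. We write $\cW_K$ for the part of $\cW$ over $K$, and integrate over it with respect to $\vol\times\mu$.

\subsection{Comparison with the Teichm\"uller flow}\label{mixing_sec}

Take $\cO$ and $U$ from Lemma~\ref{stable_lm}, and let $V$ be the neighborhood that Lemma~\ref{proper_lm} assigns to $\la_0$ and $\cO$. Simple curves embed $\ML$ in $\R^\cS$. So, after shrinking $V$, we can find a finite set $A'$ with $A\subset A'\subset\cS$ and a number $\ve>0$ such that the compact set
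$$
V'=\big\{\si\in\ML\colon|i(\si,\ga)-i(\tau_0,\ga)|\leq2\ve\ \ \forall\,\ga\in A'\big\}
$$
satisfies $V'\subset U$ and $V'\times V\subset\cQ$.

Choose a continuous function $f\colon\R^{A'}\to[0,1]$ that is positive at $\tau_0$ and supported within distance $\ve$ of it. We also regard $f$ as an element of $C_c(\widehat E)$. Choose a continuous function $\psi\colon\ML\to[0,1]$ that is positive at $\la_0$ and supported in $V$. For a function $\ell$ on $\cS$ and $\la\in\ML$, put
\begin{equation}\label{SR}
S_R(\ell,\la)=\sum_{\vp\in\Gamma}f(\vp\ell/R)\,\psi(R\,\vp\la).
\end{equation}
For $\si\in\ML$ we have $S_R(\si,\la)=S_1(\si/R,R\la)$. By \ref{L2}, $S_1$ is a continuous function with compact support on $\cQ/\Gamma$. Let $\overline S(r)$ be its mean on the level set of area $r$. By (\ref{MV}) and homogeneity, the area pushes the measure on $\cQ/\Gamma$ forward to $v_{g,n}\,d(r^d)$. Unfolding gives
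\begin{equation}\label{Sbar}
\int f\,d\mu\int\psi\,d\mu=v_{g,n}\int_0^\infty\overline S(r)\,d(r^d).
\end{equation}

The next lemma is the key observation. It allows us to replace a character by a lamination.

\begin{lemma}\label{compare_lm}
If $(\rho,\la)\in\cW$ and $\si\in\ML$ satisfies $i(\si,\la)=\ell_\rho(\la)$, then
$$
S_R(\ell_\rho,\la)-S_R(\si,\la)\longrightarrow0\qquad\text{as }R\to\infty .
$$
\end{lemma}

\begin{proof}
Only those $\vp$ with $R\vp\la\in V$ contribute to either sum. For such $\vp$ and $\ga\in A'$, we have $i(\la,\vp^{-1}\ga)=O(1/R)$, while $|\vp^{-1}\ga|$ is at least the systole. Since $\la$ is generic, $\vp^{-1}\ga$ converges to $\la$ in $\PML$, uniformly in $\vp$. By regularity,
$$
\frac{(\vp\ell_\rho)(\ga)}{i(\vp\si,\ga)}=\frac{\ell_\rho(\vp^{-1}\ga)}{i(\si,\vp^{-1}\ga)}\longrightarrow\frac{\ell_\rho(\la)}{i(\si,\la)}=1,
$$
again uniformly. Hence, if one of $\vp\ell_\rho/R$ and $\vp\si/R$ lies in the support of $f$, then the two differ by $o(1)$ in $\R^{A'}$. In that case $\vp(\si/R,R\la)\in V'\times V$ for large $R$. By \ref{L2} the number of such $\vp$ is bounded, and the lemma follows from the uniform continuity of $f$.
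\end{proof}

We also need a bound that is uniform in $\rho$. Let $S_R^U$ be the part of the sum (\ref{SR}) in which $\vp\ell/R\in U$.

\begin{lemma}\label{bound_lm}
There is $N$ such that, for $R\geq R_0$ and $(\rho,\la)\in\cW$, the sum $S^U_R(\ell_\rho,\la)$ is at most $N$, and it vanishes if $\ell_\rho(\la)>N$.
\end{lemma}

\begin{proof}
Suppose that $\vp_1$ contributes a non-zero term. Lemma~\ref{stable_lm} applies to $\vp_1\rho$ and gives
$$
\ell_\rho(\la)=\ell_{\vp_1\rho}(\vp_1\la)\leq C_0\,|R\vp_1\la|\leq C_0\max_V|\cdot| .
$$
If $\vp_2$ also contributes, apply Lemma~\ref{proper_lm} to the function $\vp_1\ell_\rho/R$ and the lamination $R\vp_1\la\in V$. It shows that $\vp_2\vp_1^{-1}$ lies in a fixed finite set.
\end{proof}

Enlarge $N$ so that $S_1\leq N$ on $\cQ$, and so that $S_1$ vanishes where the area exceeds $N$. Define a $\Gamma$-invariant function on $\cW$ by
$$
S'_R(\rho,\la)=\begin{cases}\min\big(S_R(\ell_\rho,\la),N\big)&\text{if }\ell_\rho(\la)\leq N,\\0&\text{otherwise.}\end{cases}
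$$
By Lemma~\ref{bound_lm},
\begin{equation}\label{sandwich}
S^U_R(\ell_\rho,\la)\leq S'_R(\rho,\la)\leq S_R(\ell_\rho,\la)\qquad\forall\,R\geq R_0 .
\end{equation}

\begin{proposition}\label{mix_pr}
For every Borel set $\Omega\subset\cW$ of finite measure,
$$
\lim_{R\to\infty}\int_\Omega S'_R=\int_\Omega\overline S\big(\ell_\rho(\la)\big).
$$
\end{proposition}

\begin{proof}
Let $\eta$ be a probability measure on $\ML$ that is absolutely continuous with respect to $\mu$. For $(\rho,\la)\in\Omega$ and $\eta$-almost every $\si'$, put
$$
\si=\frac{\ell_\rho(\la)}{i(\si',\la)}\,\si' .
$$
By Lemma~\ref{compare_lm} and the choice of $N$, the difference $S'_R(\rho,\la)-S_R(\si,\la)$ tends to zero and is bounded by $N$. So it suffices to find the limit of
$$
J_R=\int_{\Omega\times\ML}S_1(\si/R,R\la),
$$
where the second factor carries the measure $\eta$.

Let $J_{R,\epsilon}$ be the same integral with $\si$ replaced by $e^u\si$, averaged over $u\in[0,\epsilon]$. Scaling $\si$ commutes with the Teichm\"uller flow, and $S_1\in C_c(\cQ/\Gamma)$. Hence $J_{R,\epsilon}\to J_R$ as $\epsilon\to0$, uniformly in $R$.

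For fixed $(\rho,\la)$, the law of $e^u\si$ is absolutely continuous with respect to $\mu$. So the law of $(e^u\si,\la)$ is a finite measure on $\cQ/\Gamma$ that is absolutely continuous with respect to $\mu\times\mu$. The area of this pair is $e^u\ell_\rho(\la)$. By mixing on each level set of the area,
$$
\lim_{R\to\infty}J_{R,\epsilon}=\frac1\epsilon\int_0^\epsilon\int_\Omega\overline S\big(e^u\ell_\rho(\la)\big)\,du .
$$
Since $\overline S$ is bounded and continuous, letting $\epsilon\to0$ finishes the proof.
\end{proof}

\subsection{Unfolding (Proof of Theorems~\ref{mass_th} and~\ref{equi_th})}\label{proof_sec}

Let $K$ be a $\Gamma$-invariant Borel set. Since $\mu$ is homogeneous of degree $d$,
\begin{equation}\label{IR}
I_R:=\int_K\int_\ML f(\ell_\rho/R)\,\psi(R\la)\,d\mu(\la)\,d\vol(\rho)=\int f\,d\nu^K_R\int\psi\,d\mu .
\end{equation}
This is bounded, by Proposition~\ref{total_pr}. Let $I_R^U$ be the part of the integral where $\ell_\rho/R\in U$. The part of the support of $f$ in $E-U$ is compact and disjoint from $\ML$. So Proposition~\ref{total_pr} also gives $I_R-I^U_R\to0$.

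For $R\geq R_0$, Lemma~\ref{stable_lm} and \ref{L1} show that the integrand of $I^U_R$ vanishes almost everywhere outside $\cW$. Unfolding and (\ref{sandwich}) give
$$
I_R^U=\int_{\cW_K/\Gamma}S^U_R\ \leq\ \int_{\cW_K/\Gamma}S'_R\ \leq\ \int_{\cW_K/\Gamma}S_R\ \leq\ I_R .
$$
Therefore
\begin{equation}\label{unfold}
I_R=\int_{\cW_K/\Gamma}S'_R+o(1).
\end{equation}

We first show that $\mfm(K)$ is finite. Let $\mfm_K$ be the image of the measure on $\cW_K/\Gamma$ under $(\rho,\la)\mapsto\ell_\rho(\la)$. Rescaling $\la$ shows that $\mfm_K(rJ)=r^d\,\mfm_K(J)$ for all $r>0$ and all intervals $J\subset(0,\infty)$. Apply Proposition~\ref{mix_pr} to sets of finite measure that exhaust a fundamental domain of $\cW_K$. With (\ref{unfold}), this gives
$$
\int\overline S\,d\mfm_K\leq\limsup_{R\to\infty}I_R<\infty .
$$
Since $\overline S$ is continuous, non-negative and not zero, $\mfm_K$ is finite on some non-empty open interval. Summing a geometric series, we see that $\mfm(K)=\mfm_K((0,1])$ is finite. Hence $\mfm_K=\mfm(K)\,d(r^d)$.

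A fundamental domain for $\{\ell_\rho(\la)\leq N\}$ in $\cW_K$ therefore has finite measure, and we may take it as $\Omega$ in Proposition~\ref{mix_pr}. By (\ref{unfold}) and (\ref{Sbar}),
$$
\lim_{R\to\infty}I_R=\mfm(K)\int_0^\infty\overline S(r)\,d(r^d)=\frac{\mfm(K)}{v_{g,n}}\int f\,d\mu\int\psi\,d\mu .
$$
In view of (\ref{IR}), this says that
\begin{equation}\label{onef}
\lim_{R\to\infty}\int f\,d\nu_R^K=\frac{\mfm(K)}{v_{g,n}}\int f\,d\mu,\qquad\text{where }\int f\,d\mu>0 .
\end{equation}

Since $\nu_R^K\leq\nu^\cR_R$, every sequence $R\to\infty$ has a subsequence along which $\nu^K_R$ converges. The limit is $\Gamma$-invariant and at most $(4\pi)^d\,\widehat\mu$. By Proposition~\ref{erg_pr} it is a multiple of $\widehat\mu$, and by (\ref{onef}) the factor is $\mfm(K)/v_{g,n}$. This proves (\ref{equi}).

Put $R=2\log T$. By (\ref{trace-length}), the set $\{H\leq T\}$ lies between the two sets
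$$
\Big\{\rho\colon\max_{\ga\in A}\frac{\ell_\rho(\ga)}{R\,w_\ga}\leq1\pm\frac CR\Big\}.
$$
The boundary of $P_H$ is null by homogeneity, so (\ref{growth}) follows from (\ref{equi}). This proves Theorem~\ref{equi_th}.

Taking $K=\cR$ in (\ref{equi}) and comparing with Proposition~\ref{total_pr} gives $\mfm(\cR)=(4\pi)^dv_{g,n}$. If $\vol(K)=0$, then clearly $\mfm(K)=0$. If $\vol(K)>0$, then $\cW_K$ has positive measure by Lemma~\ref{some_lm}. So $\mfm_K\neq0$, and hence $\mfm(K)>0$. This proves Theorem~\ref{mass_th}.\qed

\section{Quasi-Fuchsian groups and Higgs bundles}

We now specialize to the sets on which $\Gamma$ acts discontinuously, and then pass to the Dolbeault side.

\subsection{Finite volume and positive density (Proof of Theorem~\ref{QF_th})}

Let $\rho\in\cB$. By the Morse lemma, (\ref{local}) holds along all simple closed geodesics for suitable $c$ and $T$. So $\rho$ is regular on $\ML-\{0\}$, and $\ell_\rho\geq c|\cdot|/T$. In particular, $h(\ell_\rho)$ has finite sublevel sets on each orbit in $\cB$. The action of $\Gamma$ on the irreducible variety $\cR$ is faithful and algebraic, so it is free outside a null set. Hence every invariant Borel set $K\subset\cB$ has a fundamental domain up to a null set. Its product with $\ML$ is a fundamental domain for the regular pairs over $K$. By Fubini's theorem,
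\begin{equation}\label{massB}
\mfm(K)=\int_{K/\Gamma}B(\rho)\,d\vol(\rho).
\end{equation}
Together with Theorems~\ref{mass_th} and~\ref{equi_th}, this proves (\ref{siegel}).

Next we bound $B$ from below. Almost every $\rho$ is in the image of $\Psi$. The ideal triangles of Section~\ref{FN_sec} then form a $\rho$-equivariant pleated surface; see \cite{Bon}. Its intrinsic metric $Y$ is hyperbolic, with the fixed boundary lengths $|\re b_p|$, where length zero means a cusp. The pleated map is $1$-Lipschitz, so $\ell_\rho\leq\ell_Y$ and $B(\rho)\geq B(Y)$.

By Bers' theorem, $Y$ has a pants decomposition whose lengths $l_j$ are bounded above in terms of $g$, $n$ and $\mft$. In Dehn--Thurston coordinates $(p_j,q_j)$ adapted to $Y$, one has the standard estimate
$$
\ell_Y(\la)\leq C\sum_{j=1}^k\Big(p_j\big(1+|\log l_j|\big)+|q_j|\,l_j\Big);
$$
see \cite[Section~3]{Mi1}. It follows that
$$
B(Y)\geq C^{-1}\prod_{j=1}^k\frac1{l_j(1+|\log l_j|)}\geq c_1>0,
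$$
where $c_1$ depends only on $g$, $n$ and $\mft$. By (\ref{massB}) and Theorem~\ref{mass_th},
$$
\vol(\cB/\Gamma)\leq(4\pi)^d\,v_{g,n}/c_1<\infty .
$$

Now let $n=0$ or $\mft=(-2,\ldots,-2)$. A quasi-Fuchsian representation is conjugate to a Fuchsian one by a bi-Lipschitz map of $\HH^3$, so $\QF\subset\cB$. Hence $\QF/\Gamma$ has finite volume. The set $\QF$ is open and non-empty, so $\delta(\QF)>0$ by Theorem~\ref{mass_th}.

The closure of $\QF$ consists of discrete faithful representations \cite{J}, and these have no elliptic elements. On the other hand, the trace of $\ga_1$ is a non-constant regular function on $\cR$, so it takes values in $(-2,2)$. Thus $\cR-\overline\QF$ is a non-empty invariant open set. It has positive density by Theorem~\ref{mass_th}, and therefore $\delta(\QF)<1$.\qed

\subsection{The Hitchin fibration (Proof of Corollary~\ref{Higgs_cr})}

Up to constant factors, $\det\Phi$ is the Hopf differential of the equivariant harmonic map $\widetilde X\to\HH^3$, and $\|\Phi\|^2_{L^2}$ is its energy. We use two known facts.

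First, the estimate behind the properness of the Hitchin map \cite{H} gives
$$
\|\Phi\|_{L^2}^2\leq C\big(1+\|\det\Phi\|_{L^1}\big).
$$
The square of the translation length of a fixed curve is bounded by a multiple of the energy. So $F(R^{-2}\det\Phi)$ vanishes unless $h(\ell_\rho)\leq CR$.

Second, let $\la\mapsto q_\la$ be the Hubbard--Masur homeomorphism $\ML\to H^0(X,K_X^2)$; see \cite{HM}. Suppose that $\ell_{\rho_j}/R_j$ converges to a generic $\la$, with $R_j\to\infty$. By Daskalopoulos, Dostoglou and Wentworth \cite{DDW}, the rescaled harmonic maps and their Hopf differentials converge along subsequences to an equivariant harmonic map to the dual tree of $\la$ and its Hopf differential. By Wolf \cite{Wo}, that differential is a fixed multiple of $q_\la$. Thus
$$
R_j^{-2}\det\Phi_j\longrightarrow c\,q_\la
$$
for a universal constant $c\neq0$.

Extend $\la\mapsto F(c\,q_\la)$ to a function $\widetilde F\in C_c(E)$, and consider the difference
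$$
F(R^{-2}\det\Phi)-\widetilde F(\ell_\rho/R)\qquad\text{at }\rho=\Psi(Rx+\mfi\theta).
$$
By Lemma~\ref{mono_lm} and the second fact, it tends to zero for almost every $(x,\theta)$. It is bounded, and by the first fact it vanishes unless $h(\ell_\rho)\leq CR$. The tail estimate in the proof of Proposition~\ref{total_pr} then shows that its $L^1(\vol)$-norm is $o(R^d)$. By Theorem~\ref{equi_th},
$$
\lim_{R\to\infty}R^{-d}\int_KF(R^{-2}\det\Phi)\,d\vol=\frac{\mfm(K)}{v_{g,n}}\int_\ML F(c\,q_\la)\,d\mu(\la).
$$
The last integral is positive because $\mu$ has full support. Dividing by the same formula for $K=\cR$ proves the corollary.\qed

\end{document}
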